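\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\sM}{\mathsf{M}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Exponential mixing and Gaussian overlap fluctuations\\ on the Nishimori line in finite dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Edwards--Anderson model on the Nishimori line on $\Z^d$, with Gaussian couplings of large but fixed range $L$. We treat fields $h\ge L^{-\kappa}$ and, for $d\ge2$, the zero-field ferromagnetic phase $\lambda\ge1+L^{-\kappa}$. There we prove that the influence of the boundary decays exponentially and that the pressure is smooth. On a large torus the overlaps of any number of replicas, taken in absolute value, have jointly Gaussian fluctuations around a single value. As $L$ grows, their covariance approaches that of the Sherrington--Kirkpatrick model.
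\end{abstract}

\section{Introduction}

On the Nishimori line the overlap of a spin glass has the same law as its magnetization \cite{N,NS}. The magnetization is expected to concentrate, so this identity is the usual argument against replica symmetry breaking on the line. For mean-field models the argument has been made rigorous and precise. El Alaoui, Krzakala and Jordan \cite{EKJ} computed the variance of the overlap. Camilli, Contucci and Mingione \cite{CCM} proved a central limit theorem (CLT) for the whole overlap array, at non-critical points where no spin-flip symmetry is spontaneously broken.

The line was discovered for lattice models, and much less is known about those. The energy is self-averaging \cite{CGN}. Correlations decay at high temperature or in a strong field \cite{DKP,AB,PW}, and there is long-range order when the disorder is weak \cite{HM,AMMSS}. The Gibbs measure is also the posterior of an inference problem, $\Z_2$ synchronization. From this point of view one obtains overlap concentration and locality of the posterior after adding a small perturbation and averaging over it, or for almost every value of it \cite{B,EM,E}. Such arguments give neither the size of the fluctuations nor a rate of decay of correlations, and they cannot exclude a phase transition at any given point.

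Kac models, in which each spin interacts weakly with all spins within distance $L$, lie between the lattice and the complete graph. For ferromagnets, the mean-field picture is known to persist at large fixed $L$ \cite{CP,BZ}. For spin glasses, Franz and Toninelli \cite{FT1,FT2} showed that the free energy and the local overlaps approach their mean-field values as $L\to\infty$, and they proposed an expansion around mean field at finite range as the next step. A high-temperature CLT for the free energy, with range proportional to the size of the system, is proved in \cite{BT}.

In this paper we take that step on the Nishimori line. We keep $L$ fixed, let the volume grow, and prove exponential mixing and a CLT for the overlap array. The results hold in a field and, at zero field, in the ordered phase down to a distance $L^{-\kappa}$ from the mean-field critical point. To our knowledge they are the first of this kind for a frustrated finite-range model outside the regimes of high temperature, strong field or weak disorder.

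The proof has two parts. First we compute the quenched free energy of a box of a few interaction ranges, with an arbitrary union of cells pinned, up to an \emph{additive error that tends to zero}. The answer is a sum of local terms. Conditional mutual informations are second differences of such free energies, so distant parts of the box are almost independent in total variation. This part uses Guerra's sum rule \cite{G}, the bound on constrained free energies of El Alaoui and Krzakala \cite{EK}, and Talagrand's cavity method \cite{T} in the form of \cite{EKJ,CCM}.

Then we pass from one box to all scales with a block coupling, in the spirit of \cite{DS,BM,BB}. The classical criteria require control of every boundary condition, which our estimate does not give. What replaces it is that a single Gibbs sample, together with the disorder, is a field with finite range of dependence.

Section~\ref{sec:def} defines the model and states the results. Section~\ref{sec:tools} contains the analysis of one box. Sections~\ref{sec:mix} and~\ref{sec:clt} prove exponential mixing and the CLT. Two computations are deferred to the Appendix.

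\section{Definitions and main results}\label{sec:def}

Fix integers $d,L\ge1$ and put $N=L^d$. Distances between sites are taken in the sup norm. Let
\[
J_{xy}=\frac1N\prod_{i=1}^d\Big(1-\frac{|x_i-y_i|}{L}\Big)_+ ,\qquad\text{so that}\qquad \sum_yJ_{xy}=1 .
\]
Let $G$ be a finite subset of $\Z^d$, or the torus $\mathbb T_n=(\Z/n\Z)^d$ with $n>2L$. For $\lambda,h\ge0$ and $\sigma\in\{-1,1\}^G$, the Hamiltonian is
\begin{equation}\label{eq:H}
-H_G(\sigma)=\sum_{\{x,y\}\subset G}\big(\sqrt{\lambda J_{xy}}\,z_{xy}+\lambda J_{xy}\big)\sigma_x\sigma_y+\sum_{x\in G}\big(\sqrt h\,z_x+h\big)\sigma_x ,
\end{equation}
where the first sum is over pairs of distinct sites and the $z$'s are independent standard Gaussians. Every coupling and field has mean equal to its variance, which is the Nishimori condition. We write $\mu_G$ for the Gibbs measure, and $\mu_G^+$ for the one in which the spins outside $G$ are fixed to $+1$. Brackets denote averages over independent replicas $\sigma^1,\sigma^2,\dots$, and $\nu=\E\langle\cdot\rangle$ is the quenched measure. The overlaps are
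\[
\tau^{ab}_x=\sigma^a_x\sigma^b_x,\qquad q_{ab}=\frac1{|G|}\sum_{x\in G}\tau_x^{ab}.
\]

We shall also use the inference picture. Draw $\sigma^*$ uniformly and observe
\[
Y_{xy}=\sqrt{\lambda J_{xy}}\,\sigma_x^*\sigma_y^*+z_{xy},\qquad Y_x=\sqrt h\,\sigma_x^*+z_x .
\]
Let $Y_G$ collect the observations whose sites lie in $G$. The gauge transformation $\sigma\mapsto\sigma\sigma^*$ maps the posterior given $Y_G$ to $\mu_G$, and revealing $\sigma^*_x$ corresponds to fixing $\sigma_x=+1$. It changes neither the $\tau^{ab}$ nor total variation distances, so we use the same symbols in both pictures. The \emph{Nishimori identities} say that, given the observations and the revealed spins, $\sigma^*$ is one more independent replica. In particular $\tau^{12}$ has the same law as $\sigma^1$ in the gauge \eqref{eq:H}.

The mean-field quantities are as follows. With $\mathsf t=\tanh(\sqrt r z+r)$ and $z$ standard Gaussian, let $F(r)=\E\,\mathsf t=\E\,\mathsf t^2$, and
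\[
\alpha(r)=\begin{pmatrix}1-F^2\\F-F^2\\ \E\,\mathsf t^4-F^2\end{pmatrix},\qquad
\sM(r)=\begin{pmatrix}
\alpha_1&-2\alpha_2&\alpha_3\\
\alpha_2&\alpha_1-\alpha_2-2\alpha_3&3\alpha_3-2\alpha_2\\
\alpha_3&4\alpha_2-6\alpha_3&\alpha_1-6\alpha_2+6\alpha_3
\end{pmatrix}.
\]
Let $\bar q$ be the largest solution of $q=F(\lambda q+h)$, let $\bar r=\lambda\bar q+h$, and set
\[
\bar\Sigma=(1-\lambda\sM(\bar r))^{-1}\alpha(\bar r)\in\R^3 .
\]
This is the formula found in \cite{EKJ,CCM} for the overlap covariances on the complete graph.

Given $M_0$ and $\kappa$, let $\mathcal R_L$ be the set of $(\lambda,h)\in[0,M_0]^2$ such that
\[
h\ge L^{-\kappa},\qquad\text{or}\qquad h=0,\quad\lambda\ge1+L^{-\kappa},\quad d\ge2 .
\]
For a set of sites $S$ we write $[\sigma_S]=\sigma_S$ if $h>0$, and $[\sigma_S]=\{\sigma_S,-\sigma_S\}$ if $h=0$.

\begin{theorem}\label{th:mix}
For each $d$ there is $\kappa>0$ with the following property. For every $M_0$ and every $L\ge L_0(d,M_0)$ there are $C,c>0$ such that, for all $(\lambda,h)\in\mathcal R_L$ and all cubes $S\subset D$ with $\dist(S,\Z^d\setminus D)\ge\ell$,
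\[
\E\,\big\|\mu_D^+([\sigma_S]\in\cdot)-\mu_D([\sigma_S]\in\cdot)\big\|_{\rm TV}\le C|D|e^{-c\ell}.
\]
\end{theorem}

\begin{theorem}\label{th:clt}
In the setting of Theorem~\ref{th:mix} there are $q_L>0$ and $\Sigma_L=(\Sigma_1,\Sigma_2,\Sigma_3)$ such that the following hold for the model on $\mathbb T_n$.
\begin{enumerate}
\item[(i)] $|\E\langle\sigma_x\sigma_y\rangle^2-q_L^2|\le Ce^{-c|x-y|}$, uniformly in $n$.
\item[(ii)] For any fixed number of replicas, the array
\[
\xi_{ab}=n^{d/2}\big(|q_{ab}|-q_L\big),\qquad a<b,
\]
converges in law under $\nu$, as $n\to\infty$, to a centered Gaussian array. The covariance of two entries is $\Sigma_1$, $\Sigma_2$ or $\Sigma_3$ according as they share two, one or no indices. If $h>0$ the absolute value can be dropped.
\item[(iii)] $|q_L-\bar q|\le L^{-d/2}$ and $|\Sigma_L-\bar\Sigma|\le L^{-\kappa}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
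In the same setting, the pressure $\lim_n n^{-d}\E\log\sum_\sigma e^{-H_{\mathbb T_n}(\sigma)}$ is $C^\infty$ in $(\lambda,h)$ on $(0,M_0)\times(L^{-\kappa},M_0)$. For $d\ge2$ and $h=0$ it is $C^\infty$ in $\lambda$ on $(1+L^{-\kappa},M_0)$.
\end{corollary}

\begin{remark}
At $h=0$ the law of $q_{12}$ is symmetric, so it consists of two Gaussian peaks of width $n^{-d/2}$ at $\pm q_L$. The width is not zero: the limiting variance of $\xi_{12}-\xi_{13}-\xi_{24}+\xi_{34}$ is $4(\Sigma_1-2\Sigma_2+\Sigma_3)$, which by (iii) is close to $4F'(\bar r)/(1-\lambda F'(\bar r))$. For $h=0$ and $\lambda<1$ the two-point function decays exponentially by information percolation \cite{AB,PW}. The onset of order therefore lies in $[1,1+L^{-\kappa}]$.
\end{remark}

\section{Methods and preliminary results}\label{sec:tools}

From now on $(\lambda,h)\in\mathcal R_L$ and $L$ is large. Put
\[
\delta=L^{-\kappa},\qquad\eta=N^{-1/(10d(d+3))},\qquad K=\lceil\delta^{-C_0}\rceil ,
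\]
where $C_0=C_0(d)$ is fixed after Lemma~\ref{lem:profile}. The letter $\Gamma$ stands for a factor $C\delta^{-C'}$, with $C'$ depending only on $d$ and $C$ independent of $L,\lambda,h$. It may change from line to line, and $a\lesssim b$ means $a\le\Gamma b$. We choose $\kappa$ last, so small that each of the finitely many powers $\delta^{-C'}$ met below is at most $\eta^{-1/4}$. A quantity is \emph{negligible} if it is at most $Ce^{-L^c}$ for some constants $C,c>0$.

Let $Q_w=w+\{0,\dots,L-1\}^d$. The cubes $Q_w$ with $w\in L\Z^d$ are called \emph{cells}. A \emph{window} $\Lambda$ is a cube with between $K$ and $K^4$ cells per side, so that $|\Lambda|\lesssim N$. In this section $\Lambda$ is a window, the spins on a union of cells $A\subset\Lambda$ are pinned, and $V=\Lambda\setminus A$. Let $\hat\Lambda=\{w:Q_w\cap\Lambda\ne\emptyset\}$ and define $U:\R^\Lambda\to\R^{\hat\Lambda}$ by $U_{wx}=N^{-1}\mathbf 1_{x\in Q_w}$. On $\Lambda$ we have
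\[
J=U^{\intercal}U,\qquad U^\intercal1=1 .
\]
For vectors, $|\cdot|$ is the Euclidean norm.

\subsection{The replica symmetric profile}

The following facts are proved in the Appendix. The concavity of $F$ is due to \cite{DAM}.

\begin{lemma}\label{lem:F}
We have $F(0)=0$, $F'(0)=1$ and $F''<0$ on $[0,\infty)$. In the coordinates $(g_1-2g_2+g_3,\ g_1-3g_2+2g_3,\ g_1)$ of $g\in\R^3$, the matrix $\sM(r)$ is triangular, with diagonal $(F'(r),F_2(r),F'(r))$ and $0\le F_2\le F'$.
\end{lemma}

Consequently, for $r\in(0,2M_0]$,
\begin{equation}\label{eq:conc}
\frac{d}{dr}\frac{F(r)}r\le-c,\qquad rF'(r)\le(1-cr)F(r).
\end{equation}
Let $m=m^A$ be the largest solution in $[0,1]^\Lambda$ of
\[
m_x=1\ \ (x\in A),\qquad m_x=F(r_x)\ \ (x\in V),\qquad r=h+\lambda Jm .
\]
It is obtained by monotone iteration from $m=1$, it increases with $A$, and it dominates every subsolution. We put $v=Um$.

\begin{lemma}\label{lem:profile}
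There are $m_*\gtrsim1$ and $\rho\in[\frac12,1)$ with $1-\rho\gtrsim1$, not depending on $\Lambda$, $A$ or $C_0$, such that:
\begin{enumerate}
\item[(a)] $m_x,r_x,\bar q\ge m_*$, $\ \lambda F'(\bar r)\le\rho$, and $\lambda F'(r_x)(Jm)_x\le\rho\, m_x$ for $x\in V$;
\item[(b)] if $A\subset A'$, then $0\le m^{A'}_x-m^A_x\lesssim\rho^{\dist(x,A'\setminus A)/L}$;
\item[(c)] if $A$ contains the outer layer of cells of $\Lambda$, then $0\le m_x-\bar q\lesssim\rho^{\dist(x,A)/L}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The lower bounds are clear if $h\ge\delta$. Let $h=0$. Since $F(s)\ge s-Cs^2$, we have $\bar q\ge c\delta$. Every $x\in\Lambda$ lies in a cube $Q\subset\Lambda$ of side $\ell=\lceil C_1\delta^{-1/2}\rceil L$. Let $o$ be its center, and let $f(y)=\prod_i\cos(\pi(y_i-o_i)/\ell)$ on $Q$ and $f=0$ elsewhere. The kernel is a product and each cosine is negative just outside $Q$. Hence $Jf\ge(1-CL^2/\ell^2)f$, and $\lambda Jf\ge(1+\delta/2)f$ if $C_1$ is large. It follows that $c\delta f$ is a subsolution for small $c$. Therefore $r_x\ge c\delta(Jf)_x\ge c'\delta(L/\ell)^d\gtrsim1$. The rest of (a) follows from \eqref{eq:conc}, because $\lambda Jm\le r$ and $\lambda\bar q\le\bar r$.

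For (b), let $\Delta=m^{A'}-m^A$, which vanishes on $A$. For $x\notin A'$, concavity gives $\Delta_x\le\lambda F'(r_x)(J\Delta)_x$. By (a), $\Delta_x/m_x\le\rho\max_{|y-x|<L}\Delta_y/m_y$, and we iterate. In (c) the constant $\bar q$ is a subsolution, and the same argument applies with $\lambda F'(\bar r)\le\rho$.
\end{proof}

We fix $C_0\ge1$ such that $(1-\rho)K\ge\delta^{-1}$. Then $\rho^{cK}$ is negligible for every $c>0$.

\subsection{Overlap concentration}

For $t\in[0,1]$, give the edges and sites of $\Lambda$ the parameters
\[
\gamma_{xy}=t\lambda J_{xy},\qquad\gamma_x=h+(1-t)\lambda(Jm)_x .
\]
Let $e$ run over edges and sites, with $\sigma_e=\sigma_x\sigma_y$ or $\sigma_x$. For a set $\Omega$ of configurations equal to $1$ on $A$, define
\[
Z_t(\Omega)=2^{-|V|}\sum_{\sigma\in\Omega}\exp\sum_e\Big(\sqrt{\gamma_e}z_e\sigma_e+\gamma_e\sigma_e-\frac{\gamma_e}2\Big),\qquad\Phi_t(\Omega)=\E\log Z_t(\Omega).
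\]
We omit $\Omega$ when there is no constraint. In that case the quenched measure $\nu_t$ satisfies the Nishimori identities. Gaussian integration by parts gives, with brackets restricted to $\Omega$,
\begin{equation}\label{eq:der}
\frac{d\Phi_t(\Omega)}{dt}=\frac\lambda2\E\langle|U\sigma-v|^2\rangle-\frac\lambda4\E\langle|U\tau^{12}-v|^2\rangle-\frac\lambda4|v|^2-\frac{\lambda|\Lambda|}{4N}.
\end{equation}
Let $\psi(r)=\E\log\cosh(\sqrt rz+r)-r/2$, so that $\psi'=F/2$. For $u\in[0,1]^{\hat\Lambda}$ set
\[
\cP_t(u)=\sum_{x\in V}\psi(R_x)+\sum_{x\in A}\frac{R_x}2-\frac{t\lambda}4|u|^2,\qquad R_x=\gamma_x+t\lambda(U^\intercal u)_x .
\]
For $u=v$ we have $R=r$. Without constraint the two expectations in \eqref{eq:der} coincide, and we obtain the sum rule
\begin{equation}\label{eq:sum}
\Phi_t=\cP_t(v)-\frac{t\lambda|\Lambda|}{4N}+\frac\lambda4\int_0^t\nu_s\big(|U\tau^{12}-v|^2\big)\,ds .
\end{equation}

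Let $\Omega^\pm=\{\sigma:|U\sigma\mp v|_\infty\le\eta\}$ and $t_1=1/(\eta N)$. We say that the symmetry is \emph{broken} at time $t$ if $h>0$, or $A\ne\emptyset$, or $t\le1-t_1$.

\begin{lemma}\label{lem:LD}
If $t\lambda\ge\eta$, then $\nu_t(\sigma\notin\Omega^+\cup\Omega^-)$ is negligible. If moreover the symmetry is broken, then $\nu_t(\sigma\notin\Omega^+)$ is negligible. The same holds with $\tau^{12}$ in place of $\sigma$.
\end{lemma}

\begin{proof}
\emph{Step 1: constrained free energies.} Put $\zeta=\eta^{d+3}=L^{-1/10}$. A profile $U\sigma$, extended by zero to $\Z^d$, changes by at most $2/L$ under a unit step. Round its values to multiples of $\zeta/2$ on a grid of mesh $\lfloor\zeta L/(10d)\rfloor$. This splits the configurations into at most $\exp(\Gamma N^{1/10}\log L)$ classes, and within a class profiles differ by at most $\zeta$.

Let $\Omega$ be a class, let $u$ be the profile of one of its elements, and let $\tilde u_w=|u_w|$. On $\Omega$,
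\[
\sum_{\{x,y\}}\gamma_{xy}\sigma_x\sigma_y\le\frac{t\lambda}2|U\sigma|^2\le t\lambda\,u\cdot U\sigma-\frac{t\lambda}2|u|^2+\Gamma\zeta^2N .
\]
The Gaussian edge term has covariance $\frac{t\lambda}2(|U\tau^{12}|^2-|\Lambda|/N)$, which is at least $t\lambda\,\tilde u\cdot U\tau^{12}-\frac{t\lambda}2|u|^2-\Gamma$. By Gaussian interpolation we may replace it with independent fields of variances $t\lambda(U^\intercal\tilde u)_x$, at a cost of at most $\frac{t\lambda}4|u|^2+\Gamma$. Here each Gaussian term is taken minus half its variance, as in the definition of $Z_t$.

Now drop the constraint. The spin at $x$ sees a Gaussian field of variance $R_x=\gamma_x+t\lambda(U^\intercal\tilde u)_x$ and mean $\gamma_x+t\lambda(U^\intercal u)_x\in[-R_x,R_x]$. Since $s\mapsto\E\log\cosh(\sqrt Rz+s)$ is even and convex,
\begin{equation}\label{eq:FP}
\Phi_t(\Omega)\le\cP_t(\tilde u)+\Gamma\zeta^2N .
\end{equation}

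\emph{Step 2: the gap.} We claim that
\begin{equation}\label{eq:gap}
\cP_t(v)-\cP_t(\tilde u)\gtrsim t\lambda|\tilde u-v|^2 .
\end{equation}
For $x\in V$, \eqref{eq:conc} gives
\[
m_x\frac{R_x^2-r_x^2}{4r_x}-\psi(R_x)+\psi(r_x)=\int_{r_x}^{R_x}\frac s2\Big(\frac{F(r_x)}{r_x}-\frac{F(s)}s\Big)ds\gtrsim(R_x-r_x)^2 .
\]
The same bound holds for $x\in A$ with $\psi(s)$ replaced by $s/2$. Let $\varphi_w=\tilde u_w/v_w$. The ratio $R_x/r_x$ is the mean of a variable that equals $1$ with probability $\gamma_x/r_x$ and $\varphi_w$ with probability $t\lambda U_{wx}v_w/r_x$. The formula for its variance gives
\[
\frac{R_x^2-r_x^2}{r_x}\le t\lambda\sum_wU_{wx}v_w\Big[\varphi_w^2-1-\Big(\varphi_w-\frac{R_x}{r_x}\Big)^2\Big].
\]
Multiply by $m_x/4$, sum over $x$, and use $\sum_xU_{wx}m_x=v_w$. We get
\[
\cP_t(v)-\cP_t(\tilde u)\ge\Gamma^{-1}|R-r|^2+\frac{t\lambda}4\sum_{x,w}m_xU_{wx}v_w\Big(\varphi_w-\frac{R_x}{r_x}\Big)^2 .
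\]
Since $|\tilde u-v|^2=\sum_{x,w}m_xU_{wx}v_w(\varphi_w-1)^2$, the triangle inequality yields \eqref{eq:gap}.

\emph{Step 3: the first assertion.} Suppose that $|\tilde u-v|_\infty<m_*\eta/4$. On the connected set $\{w:|Q_w\cap\Lambda|\ge\eta N/2\}$ we have $|u_w|\ge m_*\eta/4>2/L$, so $u$ has constant sign there. Off this set both $|u_w|$ and $v_w$ are below $\eta/2$. Hence $u$ is within $\eta$ of $v$ or of $-v$.

If $\Omega\not\subset\Omega^+\cup\Omega^-$, we can therefore choose $u$ with $|\tilde u-v|_\infty\ge m_*\eta/4$. By the Lipschitz bound, $|\tilde u-v|^2\gtrsim\eta^{d+2}N$. Together with \eqref{eq:sum}, \eqref{eq:FP} and \eqref{eq:gap}, this gives $\Phi_t-\Phi_t(\Omega)\gtrsim\zeta N$. Both $\log Z_t$ and $\log Z_t(\Omega)$ are $\Gamma\sqrt N$-Lipschitz functions of $z$. By Gaussian concentration, $\nu_t(\Omega)\le C\exp(-\zeta^2N/\Gamma)$. As $\zeta^2N\ge N^{4/5}$, the sum over classes is negligible.

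\emph{Step 4: the sign.} If $A\neq\emptyset$, then $(U\sigma)_w=v_w=1$ for a cell $Q_w\subset A$, so $\Omega^-$ is empty. Otherwise, on $\Omega^-$,
\[
\sum_x\gamma_x\sigma_x=\sum_w\big(h+(1-t)\lambda v_w\big)(U\sigma)_w\le-a,\qquad\text{with }a\gtrsim1/\eta .
\]
Let $\langle\cdot\rangle'$ be the Gibbs average without the site terms, and let $W$ be the exponential of those terms. Then $\E\langle\mathbf 1_{\Omega^-}W\rangle'\le e^{-a}$. In the inference picture $\langle W\rangle'$ is the likelihood ratio of the site observations against pure noise, so $\E[1/\langle W\rangle']\le1$. By Cauchy--Schwarz,
\[
\nu_t(\Omega^-)\le\E\big(\langle\mathbf 1_{\Omega^-}W\rangle'/\langle W\rangle'\big)^{1/2}\le e^{-a/2}.\qedhere
\]
\end{proof}

\subsection{The free energy up to a vanishing error}

For $g:\Lambda\to\R^3$ define
\[
(\cK_tg)(x)=\mathbf 1_V(x)\,t\lambda\,\sM(r_x)\sum_yJ_{xy}g(y),\qquad\alpha^A(x)=\mathbf 1_V(x)\,\alpha(r_x).
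\]
By Lemma~\ref{lem:F}, $\cK_t$ is block triangular. By Lemma~\ref{lem:profile}(a), its diagonal blocks have norm at most $\rho$ for the norm $\max_x|g(x)|/m_x$. Hence, in the sup norm,
\begin{equation}\label{eq:K}
\|\cK_t^j\|\lesssim(j+1)\rho^j\lesssim\rho^{j/2},\qquad\|(1-\cK_t)^{-1}\|\lesssim1 .
\end{equation}
Put $X^{ab}=U\tau^{ab}-v$ and
\[
g_w(x)=\Big(\nu_t\big((\tau_x^{12}-m_x)X_w^{12}\big),\ \nu_t\big((\tau_x^{13}-m_x)X_w^{12}\big),\ \nu_t\big((\tau_x^{34}-m_x)X_w^{12}\big)\Big).
\]

\begin{lemma}[Cavity computation]\label{lem:cav}
If the symmetry is broken at time $t$, then for all $w\in\hat\Lambda$ and $x\in\Lambda$,
\[
\big|g_w-(1-\cK_t)^{-1}(U_{w\cdot}\,\alpha^A)\big|_\infty\lesssim\frac\eta N,\qquad|\nu_t(\tau_x^{12})-m_x|\lesssim\frac1N .
\]
\end{lemma}

Here $U_{w\cdot}\,\alpha^A$ is the function $y\mapsto U_{wy}\alpha^A(y)$. The proof is in the Appendix.

Write $\Phi^A$ for $\Phi_1$ with pinned set $A$, and define
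\[
\omega^A_x=\mathbf 1_V(x)\psi(r_x)+\mathbf 1_A(x)\frac{r_x}2-\frac\lambda4m_x(Jm)_x-\frac\lambda{4N}+\frac\lambda4\int_0^1\big[(1-\cK_t)^{-1}(J_{x\cdot}\,\alpha^A)\big]_1(x)\,dt .
\]

\begin{lemma}\label{lem:loop}
If $h>0$ or $A\ne\emptyset$, then $|\Phi^A-\sum_x\omega_x^A|\lesssim\eta$. If $h=0$, then $\Phi^\emptyset\le\sum_x\omega_x^\emptyset+\log2+\Gamma\eta$. Moreover, for $A\subset A'$,
\begin{equation}\label{eq:loc}
|\omega_x^A-\omega_x^{A'}|\lesssim\rho^{\dist(x,A'\setminus A)/(10L)} .
\end{equation}
\end{lemma}

\begin{proof}
We have $\nu_t(|X^{12}|^2)=\sum_{w,x}U_{wx}\,g_w(x)_1$. When the symmetry is broken, Lemma~\ref{lem:cav} shows that this equals $\sum_x[(1-\cK_t)^{-1}(J_{x\cdot}\alpha^A)]_1(x)+O(\Gamma\eta)$. Inserting this in \eqref{eq:sum} proves the first claim.

Let $h=0$ and $A=\emptyset$. The same computation evaluates $\Phi_{1-t_1}$. At $t=1$ we have $Z_1(\Omega^+)=Z_1(\Omega^-)$, so
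\[
\log Z_1-\log 2Z_1(\Omega^+)=-\log\mu_\Lambda(\Omega^+\cup\Omega^-).
\]
This quantity has negligible mean. Indeed, it is at most twice the Gibbs weight of the complement when that weight is below $1/2$. The other case has negligible probability by Lemma~\ref{lem:LD}, and there the bound $|\Lambda|\log2+2\max|H_\Lambda|$ suffices. Next apply \eqref{eq:der} to $\Omega^+$ and drop its second term:
\[
\Phi_1(\Omega^+)\le\Phi_{1-t_1}+t_1\Big(\frac\lambda2\eta^2|\hat\Lambda|-\frac\lambda4|v|^2-\frac{\lambda|\Lambda|}{4N}\Big).
\]
We have $t_1\eta^2|\hat\Lambda|\lesssim\eta$, and the part of the integral in $\sum_x\omega_x^\emptyset$ over $[1-t_1,1]$ is $O(\Gamma t_1)$. The second claim follows.

For \eqref{eq:loc} let $\ell=\dist(x,A'\setminus A)/L$. The terms outside the integral are handled by Lemma~\ref{lem:profile}(b). Expand the resolvent in powers of $\cK_t$. By \eqref{eq:K}, the terms of order $j>\ell/4$ contribute $O(\Gamma\rho^{\ell/8})$. The others involve only sites within distance $\ell L/4$ of $x$, where the two vectors $r$ differ by $O(\Gamma\rho^{\ell/2})$. Replace the factors one at a time and use \eqref{eq:K} again.
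\end{proof}

We can now state the estimate on one window. Below, $\mathrm I$ is mutual information and $\mathrm H$ is entropy.

\begin{lemma}\label{lem:window}
Let $A,S,T$ be disjoint unions of cells of a window $\Lambda$, with $S,T\ne\emptyset$ and $\dist(S,T)\ge KL/2$. Then
\[
\mathrm I(\sigma^*_S;\sigma^*_T\mid Y_\Lambda,\sigma^*_A)\lesssim\eta\quad\text{if }A\ne\emptyset,\qquad \mathrm I([\sigma^*_S];\sigma^*_T\mid Y_\Lambda)\lesssim\eta .
\]
\end{lemma}

\begin{proof}
By Bayes' rule, $\mathrm H(\sigma_A^*\mid Y_\Lambda)=|A|\log2+\Phi^\emptyset-\Phi^A$. Therefore
\[
\mathrm I(\sigma^*_S;\sigma^*_T\mid Y_\Lambda,\sigma^*_A)=\Phi^{A\cup S\cup T}+\Phi^A-\Phi^{A\cup S}-\Phi^{A\cup T}.
\]
Each site is at distance at least $KL/4$ from $S$ or from $T$. By \eqref{eq:loc}, the corresponding second difference of $\sum_x\omega_x$ is negligible. This proves the lemma if $h>0$ or $A\ne\emptyset$.

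If $h=0$ and $A=\emptyset$, it gives $\mathrm I(\sigma^*_S;\sigma^*_T\mid Y_\Lambda)\le\log2+\Gamma\eta$. By the chain rule and spin-flip symmetry, the left side equals
\[
\mathrm I([\sigma^*_S];\sigma^*_T\mid Y_\Lambda)+\log2-\mathrm H(\sigma_S^*\mid Y_\Lambda,[\sigma_S^*],\sigma_T^*).
\]
Apply Lemma~\ref{lem:LD} with pinned set $T$. Outside a negligible event, a sample from the posterior given $\sigma_T^*$ has positive overlap with $\sigma^*$ on $S$. It thus determines the missing sign, and the last entropy is negligible by Fano's inequality.
\end{proof}

\section{Proof of Theorem \ref{th:mix}}\label{sec:mix}

In this section we use the inference picture, so $\mu_D$ is the posterior given $Y_D$. Tile $\Z^d$ with \emph{blocks}, which are cubes of $K^d$ cells. Distances between blocks are sup distances in the lattice of blocks, and blocks at distance one are adjacent. For a block $B$, let $\Lambda(B)$ be the window formed by $B$ and its neighbors, and let $T(B)$ be its outer layer of cells.

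Let $D$ be a cube of blocks, let $\partial$ be its outer layer of blocks, and let $S\subset D$ be a cube of blocks at distance $\ell$ from $\partial$. We shall prove that
\begin{equation}\label{eq:block}
\E\big\|\mu_D([\sigma_S]\in\cdot\mid\sigma_\partial=\sigma^*_\partial)-\mu_D([\sigma_S]\in\cdot)\big\|_{\rm TV}\le C|D|e^{-c\ell},
\end{equation}
with $C,c$ depending only on $d$.

\subsection{Local defects}

Fix $B$ and write $\Lambda=\Lambda(B)$, $T=T(B)$. For a configuration $\sigma$ let
\[
\beta_B(\sigma)=\max_A\big\|\mu_\Lambda(\sigma_B\in\cdot\mid\sigma_{A\cup T})-\mu_\Lambda(\sigma_B\in\cdot\mid\sigma_A)\big\|_{\rm TV}.
\]
The maximum is over unions of blocks $A\subset\Lambda\setminus B$, and $\sigma_B$ is replaced by $[\sigma_B]$ when $A=\emptyset$. If $h=0$, we reset $\beta_B(\sigma)=1$ unless
\begin{equation}\label{eq:typ}
\sum_{x\in Q,\,y\in Q'}\sigma_x\sigma_y\,\mu_\Lambda(\tilde\sigma_x\tilde\sigma_y)>0\qquad\text{for all cells }Q,Q'\subset\Lambda ,
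\end{equation}
where $\tilde\sigma$ is the integration variable. Note that $\beta_B(\sigma)$ depends only on $\sigma_\Lambda$ and $Y_\Lambda$.

For $\sigma=\sigma^*$, the sum in \eqref{eq:typ} is $N^2$ times the Gibbs average of the product of the overlaps between $\sigma^*$ and $\tilde\sigma$ on $Q$ and on $Q'$. That product is at least $m_*^2/4$ on $\Omega^+\cup\Omega^-$. By Lemma~\ref{lem:LD} and Markov's inequality, \eqref{eq:typ} fails with negligible probability. With Lemma~\ref{lem:window} and Pinsker's inequality we get
\begin{equation}\label{eq:p}
\E\beta_B(\sigma^*)\le p,\qquad\text{where }p=p(L)\to0\text{ as }L\to\infty .
\end{equation}

\subsection{The coupling}

Given $Y_D$, we build two configurations $\sigma,\sigma'$ block by block. In each of them, newly revealed spins are always drawn from $\mu_D$ conditioned on the spins of that configuration already revealed. Thus both $(\sigma,Y_D)$ and $(\sigma',Y_D)$ will have the law of $(\sigma^*,Y_D)$.

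Revealed blocks are either \emph{dirty} or \emph{clean}, and $\cD$ is the set of dirty blocks. On a clean block $B'$ we have $\sigma_{B'}=\epsilon_{B'}\sigma'_{B'}$ for a sign $\epsilon_{B'}$, which is $+1$ if $h>0$. At the start we reveal $\sigma_\partial$ and $\sigma'_\partial$, independently given $Y_D$, and set $\cD=\partial$.

In one step we examine an unrevealed block $B\subset D$ at distance exactly $2$ from $\cD$. Blocks at distance $2$ from $\cD\setminus\partial$ have priority, and ties are broken in a fixed order. The revealed part $A$ of $\Lambda(B)$ is clean. Let $b$ and $b'$ be the conditional expectations of $\beta_B(\sigma)$ and $\beta_B(\sigma')$ given $Y_D$ and the past, and let $b_0=7^{-d}/4$.

\begin{itemize}
\item Suppose $b+b'\le b_0$. If $h=0$, then $\sigma_A$ and $\sigma'_A$ both have extensions satisfying \eqref{eq:typ}, which forces all the signs $\epsilon_{B'}$ in $A$ to be equal. In all cases, by the Markov property and convexity, the conditional law of $\sigma_B$ is within $b$ of $\mu_{\Lambda(B)}(\sigma_B\in\cdot\mid\sigma_A)$, and likewise for $\sigma'$. (If $A=\emptyset$, this refers to $[\sigma_B]$.) We can therefore reveal $\sigma_B$ and $\sigma_B'$ in such a way that, with probability at least $1-b_0$, they agree up to the common sign of $A$. If $A=\emptyset$, we ask instead that $[\sigma_B]=[\sigma'_B]$. When this happens $B$ becomes clean. Otherwise the step is a \emph{failure of the first kind}.
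\item If $b+b'>b_0$, the step is a \emph{failure of the second kind}.
\end{itemize}
After a failure of either kind, we reveal the rest of $\Lambda(B)$ in both configurations and declare all of $\Lambda(B)$ dirty. The windows of different failed blocks are disjoint. Adjacent clean blocks carry the same sign, since the earlier one belonged to $A$ when the later one was examined.

We stop when no block can be examined. Suppose that $\dist(S,\cD)\ge3$ at that time. Let $\mathcal W$ be the connected component containing $S$ of the set of blocks of $D$ at distance at least $3$ from $\cD$. No block of $\mathcal W$ is revealed, and every block of its outer boundary is clean.

If $h=0$, then $d\ge2$ and $\cD$ is connected, so the complement of $\mathcal W$ is connected. The outer boundary of a finite connected set with connected complement is connected. (This is \cite[Lemma 2]{Ti}, applied to the sup-distance lattice, whose cycle space is generated by triangles.) The boundary of $\mathcal W$ therefore carries a single sign $\epsilon$. If $h>0$, take $\epsilon=1$. By the Markov property we can complete the construction with $\sigma_{\mathcal W}=\epsilon\sigma'_{\mathcal W}$.

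Given $Y_D$, $\sigma_\partial$ and $\sigma'_\partial$, the two configurations have laws $\mu_D(\cdot\mid\sigma_\partial)$ and $\mu_D(\cdot\mid\sigma'_\partial)$. Averaging over $\sigma'_\partial$, we see that the left side of \eqref{eq:block} is at most $\Pp(\dist(S,\cD)\le2)$.

\subsection{Failures do not spread}

A \emph{run} consists of a step at a block without priority, called its root, and of the priority steps that follow it. A root is at distance $2$ from $\partial$. When a run starts no block has priority, so every later block of the run is at distance $3$ from an earlier failed block of the same run. If $\dist(S,\cD)\le2$, some run therefore contains at least $(\ell-5)/3$ failures. It suffices to show that, for a fixed root, a run contains $k$ failures with probability at most $Ce^{-ck}$.

To each step of the run attach the variable
\[
\theta=\mathbf 1_{\rm failure}-b_0^{-1}\big(\beta_B(\sigma)+\beta_B(\sigma')\big)\mathbf 1_{\text{second kind}}-2b_0 ,
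\]
and set $\theta=-b_0$ after the run has ended. These variables are bounded. Each is known at the end of its step, because a failure reveals the whole window. Each has conditional mean at most $-b_0$. By Azuma's inequality, outside an event of probability $Ce^{-ck}$, the sum of the first $j$ of them is negative for all $j\ge k$.

The $k$-th failure, if it occurs, occurs at a step $j\in[k,7^dk]$, so $2b_0j\le k/2$. Let $\mathcal B$ be the set of the first $k$ failed blocks. Negativity of the sum gives
\begin{equation}\label{eq:many}
\sum_{B\in\mathcal B}\beta_B(\sigma)>\frac{b_0k}4\qquad\text{or}\qquad\sum_{B\in\mathcal B}\beta_B(\sigma')>\frac{b_0k}4 .
\end{equation}
The set $\mathcal B$ contains the root and is connected by jumps of length $3$, so it has at most $C^k$ possible values. Fix one whose windows are disjoint. Since $(\sigma,Y_D)$ has the law of $(\sigma^*,Y_D)$, the variables $\beta_B(\sigma)$, $B\in\mathcal B$, are independent. By \eqref{eq:p} and convexity, $\E\,p^{-\beta_B(\sigma)}\le2$. The same is true for $\sigma'$. So \eqref{eq:many} holds for some $\mathcal B$ with probability at most $2(2C)^kp^{b_0k/4}$, which is at most $2e^{-k}$ for large $L$. This proves \eqref{eq:block}.

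\subsection{Conclusion of the proof}

Let $S\subset D$ now be arbitrary cubes of sites with $\dist(S,\Z^d\setminus D)\ge\ell$. Let $\mu$ be the posterior on a set or torus containing $D$, possibly with some spins outside $D$ revealed, and let $\sigma$ be a sample from $\mu$. Then
\begin{equation}\label{eq:mix}
\E\big\|\mu([\sigma_S]\in\cdot\mid\sigma_{D^c})-\mu_D([\sigma_S]\in\cdot)\big\|_{\rm TV}\le C|D|e^{-c\ell/(KL)} .
\end{equation}
To see this, choose cubes of blocks $S'\supset S$ and $D'\subset D$ such that $S'$ is at block distance at least $\ell/(KL)-C$ from the outer layer $\partial$ of $D'$. Each measure in \eqref{eq:mix} is an average of the measures $\mu_{D'}(\cdot\mid\sigma_\partial)$, where $(\sigma_\partial,Y_{D'})$ has the law of $(\sigma_\partial^*,Y_{D'})$. By \eqref{eq:block}, each is close to $\mu_{D'}$. Theorem~\ref{th:mix} is the case in which all spins outside $D$ are revealed. \qed

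\begin{proof}[Proof of Corollary~\ref{cor}]
The derivatives of the pressure on $\mathbb T_n$ in $h$ and in $\lambda$ are $\frac12(1+\nu(\tau_0^{12}))$ and $\frac14\sum_{y\ne0}J_{0y}(1+\nu(\tau_0^{12}\tau_y^{12}))$. Let $f_n$ be either of them, or only the second if $h=0$. By \eqref{eq:mix}, $f_{n+1}-f_n$ is exponentially small in $n$, uniformly on $\mathcal R_L$. By Gaussian integration by parts, its derivatives of order $j$ are bounded by $C_jn^{dj}$. The Landau--Kolmogorov interpolation inequality then shows that all its derivatives are summable in $n$, locally uniformly on the stated sets.
\end{proof}

\section{Proof of Theorem \ref{th:clt}}\label{sec:clt}

We work on $\mathbb T_n$. We write $\varepsilon(k)$ for any bound of the form $(Lk)^Ce^{-ck/(KL)}$, with $C,c>0$ depending only on $d$ and on the number of replicas. All scales $k$ lie between $1$ and $n/20$.

\subsection{Removing the sign}

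Let $h=0$ and fix two replicas. Call a site $w$ \emph{bad} if $|(U\tau^{12})_w|<m_*/2$, and \emph{good} otherwise. The \emph{sign} of a good site is that of $(U\tau^{12})_w$. Good sites at distance one have the same sign. A $*$-path is a path whose steps have sup norm one.

\begin{lemma}\label{lem:peierls}
The $\nu$-probability that a given site starts a $*$-path of bad sites of diameter at least $k$ is at most $\varepsilon(k)$.
\end{lemma}

\begin{proof}
Tile a neighborhood of the site with blocks, and call a block bad if it contains a bad site. Whether $B$ is bad depends only on $[\sigma^1_S]$ and $[\sigma^2_S]$, where $S$ is $B$ enlarged by one layer of cells. With $\Lambda=\Lambda(B)$ let
\[
\tilde\beta_B(\sigma)=\big\|\mu_\Lambda([\sigma_S]\in\cdot\mid\sigma_{T(B)})-\mu_\Lambda([\sigma_S]\in\cdot)\big\|_{\rm TV},\qquad\pi_B=\mu_\Lambda^{\otimes2}(B\text{ is bad}).
\]
By Lemmas~\ref{lem:window} and~\ref{lem:LD}, both have mean at most some $p=p(L)\to0$.

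Take $j$ blocks with disjoint windows, and condition on the data and on both replicas outside the sets $\Lambda(B)\setminus T(B)$. The blocks are then bad independently, with probabilities at most $\tilde\beta_B(\sigma^1)+\tilde\beta_B(\sigma^2)+\pi_B$. Expand the product of these bounds. In each of the $3^j$ terms, one of the three types occurs at least $j/3$ times. Factors of one type are independent, and the others are at most $1$. So all $j$ blocks are bad with probability at most $3^jp^{j/3}$.

A bad path of diameter $k$ yields a path of $i\ge k/(KL)-1$ distinct bad blocks, at least $i/5^d$ of which have disjoint windows. There are at most $3^{di}$ such paths, and $p$ is small.
\end{proof}

Consider the planar square $x+([-k,k]^2\times\{0\}^{d-2})$. If it is crossed in both directions by nearest-neighbor paths of good sites, then all these crossings have the same sign, which we call $s_k(x)$. Otherwise put $s_k(x)=0$. For $x'$ equal to $x$ or a nearest neighbor of it, and $k'\in\{k,k+1\}$, we have
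\begin{equation}\label{eq:sign}
\nu\big(s_k(x)=s_{k'}(x')\ne0\big)\ge1-\varepsilon(k).
\end{equation}
Indeed, by Lemma~\ref{lem:peierls} and planar duality, outside an event of probability $\varepsilon(k)$ both squares are crossed in both directions, and the rectangle $x+([-k-2,k+2]\times[-k+1,k-1]\times\{0\}^{d-2})$ has a good horizontal crossing. That crossing meets every vertical crossing of the first square, and comes within distance one of every vertical crossing of the second.

Define $s_k^{ab}$ in this way for each pair of replicas. If $h>0$, put $s^{ab}_k\equiv1$. In both cases
\[
\chi^{ab}_{x,k}=s_k^{ab}(x)\,\tau_x^{ab}
\]
depends only on $[\sigma_S^a]$ and $[\sigma_S^b]$, where $S$ is the cube of radius $k+L$ around $x$.

\subsection{Clustering and the central limit theorem}

We use two facts.
\begin{enumerate}
\item[(A)] If $k\le k'$, then $\chi_{x,k}=\chi_{x,k'}$ with probability at least $1-\varepsilon(k)$. This follows from \eqref{eq:sign}.
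\item[(B)] Let $S_i\subset D_i$ be cubes, with the $D_i$ at mutual distance at least $L$ and $\dist(S_i,D_i^c)\ge\ell$. Up to an error $C\sum_i|D_i|e^{-c\ell/(KL)}$ in total variation, the variables $\chi_{x,k}^{ab}$ determined by the sets $S_i$ have the joint law that they would have under independent copies of the models on the $D_i$. This follows from \eqref{eq:mix}, by conditioning on the replicas outside $\bigcup_iD_i$ and using the independence of the $Y_{D_i}$.
\end{enumerate}

By (B), $\nu(\chi_{x,k})$ is within $\varepsilon(k)$ of a number that does not depend on $n$. By (A), these numbers converge as $k\to\infty$ to a limit $q_L$, and $|\nu(\chi_{x,k})-q_L|\le\varepsilon(k)$. We show in the next subsection that $q_L>0$.

For (i), take $k=\lfloor|x-y|/20\rfloor$. Applying \eqref{eq:sign} along a path from $x$ to $y$, and then (B), we get
\[
\E\langle\sigma_x\sigma_y\rangle^2=\nu(\tau_x^{12}\tau_y^{12})=\nu(\chi^{12}_{x,k}\chi^{12}_{y,k})+O(\varepsilon(k))=q_L^2+O(\varepsilon(k)).
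\]

For (ii), let $k_n=\lfloor(\log n)^2\rfloor$ and $\chi_x=\chi_{x,k_n}$. Then $\varepsilon(k_n)$ decays faster than any power of $n$. By \eqref{eq:sign}, with probability tending to one, each $s^{ab}_{k_n}$ is a nonzero constant on the torus. On that event $|q_{ab}|=|n^{-d}\sum_x\chi^{ab}_x|$. Since $q_L>0$, it is enough to prove the CLT for
\[
n^{-d/2}\sum_x\big(\chi_x^{ab}-\nu(\chi_x^{ab})\big).
\]
By (A) and (B), for $x\neq y$,
\begin{equation}\label{eq:cov}
|\Cov(\chi_x^{ab},\chi_y^{cd})|\le\varepsilon(|x-y|),
\end{equation}
and each covariance converges as $n\to\infty$. Let $\Sigma_1,\Sigma_2,\Sigma_3$ be the sums over $y$ of the limits of $\Cov(\chi_0^{12},\chi_y^{cd})$ for $cd=12,13,34$.

Pack the torus with cubes of side $\lfloor(\log n)^3\rfloor$, separated by corridors of width $\lfloor(\log n)^{5/2}\rfloor$. The remaining sites number $o(n^d)$, so by \eqref{eq:cov} their contribution has vanishing variance. By (B), up to an error smaller than any power of $n$, the sums over the cubes may be replaced with independent random vectors bounded by $C(\log n)^{3d}$. By \eqref{eq:cov}, their covariances per site converge to $\Sigma_L$. Lindeberg's theorem gives (ii).

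\subsection{Comparison with mean field}

Let $k=K^2L$, so that $\varepsilon(k)$ is negligible. By translation invariance, \eqref{eq:cov} and (A), up to negligible errors,
\[
q_L=\nu(\chi^{12}_{0,k}),\qquad\Sigma_L=\Big(\sum_{|y|\le k}\Cov\Big(\frac1N\sum_{x\in Q_0}\chi^{12}_{x,k},\ \chi^{cd}_{y,k}\Big)\Big)_{cd=12,13,34}
\]
for all large $n$. Let $\Lambda$ be a window with $K^4$ cells per side, centered near the origin, and let $A$ be its outer layer of cells. By \eqref{eq:mix} we may compute the right sides in $\Lambda$ with $A$ pinned, again with negligible errors. There Lemma~\ref{lem:LD} shows that, if $h=0$, all the signs involved are $+1$ outside a negligible event. So we may replace $\chi$ by $\tau$.

Lemmas~\ref{lem:cav} and~\ref{lem:profile}(c) now give $|q_L-\bar q|\lesssim1/N$. In particular $q_L>0$. Lemma~\ref{lem:cav} also gives
\[
\Sigma_L=\sum_{|y|\le k}g_0(y)+O(\Gamma/N)=\sum_{j\ge0}\ \sum_{|y|\le k}\big[\cK_1^j(U_{0\cdot}\,\alpha^A)\big](y)+O(\Gamma\eta).
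\]
By \eqref{eq:K}, the terms with $j\ge K^2-1$ are negligible. In the other terms the restriction on $y$ has no effect, and by Lemma~\ref{lem:profile}(c) we may replace each $r_x$ with $\bar r$. Since $\sum_yJ_{xy}=\sum_yU_{0y}=1$, the $j$-th term becomes $(\lambda\sM(\bar r))^j\alpha(\bar r)$. These terms sum to $\bar\Sigma$, and the tail is negligible because $\lambda F'(\bar r)\le\rho$. Hence $|\Sigma_L-\bar\Sigma|\lesssim\eta$, which proves (iii). \qed

\section{Conclusions and perspectives}

For large fixed range, the mean-field description of the Nishimori line holds on the lattice down to the level of fluctuations. At every point of $\mathcal R_L$ the overlap has one Gaussian peak in a field and two at zero field, correlations cluster exponentially, and no further phase transition occurs.

Our results leave out three things. The first is the neighborhood of size $L^{-\kappa}$ of the critical point, where we have made no attempt to optimize $\kappa$. The second is the strip $0<h<L^{-\kappa}$, where the field may be too weak to select a sign inside one window. The third is the nearest-neighbor model. The coupling of Section~\ref{sec:mix} uses the size of $L$ only through the one-window estimate \eqref{eq:p}. It is therefore a finite-size criterion that makes sense for any finite-range model on the Nishimori line, and the open problem is to verify it when the range is short.

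The concavity of $F$ is what makes the profile stable for every pinned set. For priors with a first-order transition this can fail near a pinned region, and an additional argument would be needed.

\appendix
\section{Intermediate results}

\subsection{Proof of Lemma \ref{lem:F}}

As a function of $r$, the posterior mean of a single spin is a martingale with quadratic variation $(1-\mathsf t^2)^2\,dr$. Hence
\[
F'=\E(1-\mathsf t^2)^2=\alpha_1-2\alpha_2+\alpha_3,\qquad F''=-2\,\E(1-\mathsf t^2)^2(1-3\mathsf t^2).
\]
Put $F_2=\alpha_1-3\alpha_2+2\alpha_3=\E(1-\mathsf t^2)(1-2\mathsf t^2)$, which is at most $F'$. For $r>0$ and even $f$ we have $\E f(\sqrt rz+r)=\int f\cosh\cdot\,G$, where $G$ is a positive multiple of $e^{-x^2/2r}$. Therefore
\[
F_2=\int(\sech\tanh)'\,G\ge0,\qquad-\frac{F''}2=\int\big[(\sech^3\tanh)'+\sech^3\tanh^2\big]G>0 ,
\]
by integration by parts, since $xG'(x)\le0$. Also $F''(0)=-2$.

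Let $(y_1,y_2,y_3)$ be the coordinates in the statement. Direct multiplication shows that $\sM$ maps them to
\[
\big(F'y_1,\ \ F_2y_2,\ \ F'y_3+(4\alpha_2-3\alpha_3)y_1+2(\alpha_3-\alpha_2)y_2\big).\tag*{\qed}
\]

\subsection{Proof of Lemma \ref{lem:cav}}

Fix $t$, write $\nu=\nu_t$, and let $\cV=N^{-1}+\max_w\nu((X_w^{12})^2)$. Note that $N^{-1}\sqrt\cV\le\eta\cV$. On $A$ we have $\tau_x^{ab}=m_x=1$, so $g_w$ vanishes there.

Fix $x\in V$. For $s\in[0,1]$, multiply the parameters of the edges at $x$ by $s$, and add $(1-s)t\lambda\sum_{y\ne x}J_{xy}m_y$ to $\gamma_x$. Let $\nu^s$ be the resulting quenched measure, so that $\nu^1=\nu$. Under $\nu^0$ the replicas of $\sigma_x$ are independent of the other spins, and they are those of a single spin with parameter $r_x+O(1/N)$. Put
\[
\Xi^{ab}=t\lambda\sum_{y\ne x}J_{xy}(\tau_y^{ab}-m_y)=t\lambda(U^\intercal X^{ab})_x+O(1/N),\qquad\Theta^{ab}=\tau_x^{ab}\,\Xi^{ab}.
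\]
Let $f$ be a function of the variables $\tau^{ab}$ with $a,b\le k$. Regard one replica as $\sigma^*$ and integrate by parts, as in \cite{EKJ,CCM}. This gives
\begin{equation}\label{eq:cavder}
\frac{d\nu^s(f)}{ds}=\nu^s\Big(f\Big[\sum_{a<b\le k}\Theta^{ab}-(k-1)\sum_{a\le k}\Theta^{a,k+1}+\binom k2\Theta^{k+1,k+2}\Big]\Big).
\end{equation}
Since $\Xi$ is bounded, Gronwall's lemma gives $\nu^s(f)\le C\nu(f)$ for $f\ge0$.

Let $W=X_w^{12}-U_{wx}(\tau_x^{12}-m_x)$, which does not involve the spins at $x$. Both $W$ and $\Xi^{ab}$ have second moments at most $C\cV$ under $\nu^s$. Moreover $|\Xi^{ab}|\le C\eta$ outside a negligible event. This is trivial if $t\lambda<\eta$, and it follows from Lemma~\ref{lem:LD} otherwise. Therefore
\begin{equation}\label{eq:third}
\nu^s\big(|\Xi^{ab}\,\Xi^{cd}\,W|\big)\le C\eta\cV .
\end{equation}

Let $P$ be the pair $12$, $13$ or $34$, corresponding to $i=1,2,3$. Then
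\[
g_w(x)_i=U_{wx}\,\nu\big((\tau_x^P-m_x)(\tau_x^{12}-m_x)\big)+\nu\big((\tau_x^P-m_x)W\big).
\]
By \eqref{eq:cavder}, the first term is $U_{wx}(\alpha_i(r_x)+O(\sqrt\cV))$. We expand the second in $s$. Its value at $s=0$ is $O(N^{-1}\sqrt\cV)$, and its second derivative is $O(\eta\cV)$ by \eqref{eq:third}. Its first derivative at $s=0$ is the combination, with the coefficients of \eqref{eq:cavder}, of the products
\[
\nu^0\big((\tau_x^P-m_x)\tau_x^{cd}\big)\ \nu^0(\Xi^{cd}W).
\]
The first factor is $\alpha_j(r_x)+O(1/N)$, where $j=3-|P\cap\{c,d\}|$. By \eqref{eq:cavder}, \eqref{eq:third} and the symmetry between replicas, the second factor is $t\lambda(Jg_w)(x)_l+O(\eta\cV)$, where $l=3-|\{1,2\}\cap\{c,d\}|$.

For $P=12,13,34$ we take $k=2,3,4$ respectively. Collecting the coefficients of $l=1,2,3$ gives
\begin{align*}
P=12:&\quad(\alpha_1,\ -2\alpha_2,\ \alpha_3),\\
P=13:&\quad(\alpha_2,\ \alpha_1+\alpha_2-2(\alpha_2+\alpha_3),\ -2\alpha_2+3\alpha_3),\\
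P=34:&\quad(\alpha_3,\ 4\alpha_2-6\alpha_3,\ \alpha_1-6\alpha_2+6\alpha_3).
\end{align*}
These are the rows of $\sM(r_x)$. We have shown that
\[
g_w=U_{w\cdot}\,\alpha^A+\cK_tg_w+O(\eta\cV)
\]
in the sup norm. Since $\nu((X_w^{12})^2)=\sum_xU_{wx}g_w(x)_1$, \eqref{eq:K} gives $\cV\le\Gamma/N+\Gamma\eta\cV$. Hence $\cV\lesssim1/N$, and the first assertion follows by applying $(1-\cK_t)^{-1}$.

Finally, let $\Delta_x=\nu(\tau_x^{12})-m_x$. The same expansion with $f=\tau_x^{12}$ gives $\Delta_x=t\lambda F'(r_x)(J\Delta)_x+O(\cV)$ on $V$, while $\Delta=0$ on $A$. By Lemma~\ref{lem:profile}(a), $|\Delta|_\infty\lesssim1/N$. \qed

\end{document}
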